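\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\title{Local conjugacy of polynomial vector fields is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We ask whether one can decide if two polynomial vector fields agree near a singular point up to a change of coordinates. Combining the Lee--Nam construction, as extended by Bell, with Roberts's counterexample to Hilbert's fourteenth problem, we show that one cannot. This holds in the formal, smooth, and analytic categories, even for a fixed hyperbolic linear part. We deduce similar results for polynomial automorphisms, Hamiltonians, and first integrals.
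\end{abstract}
\maketitle

\section{Introduction}

Let $X$ and $X'$ be vector fields defined near the origin of $\R^n$ or $\C^n$ and vanishing there. They are \emph{conjugate} if $\Phi_*X=X'$ for some change of coordinates $\Phi$ fixing the origin, and \emph{orbitally equivalent} if $\Phi_*X=\psi X'$ with $\psi(0)\ne0$. One may take $\Phi$ and $\psi$ to be formal, smooth (that is, $C^\infty$), or analytic. The problem of recognizing conjugate singular points goes back to Poincar\'e's thesis \cite{Poi}. His method is to remove the terms of the Taylor series one degree at a time. If the linear part is diagonal, what survives is a \emph{Poincar\'e--Dulac normal form}, a field that commutes with its linear part.

When the convex hull of the eigenvalues avoids $0$, this solves the problem. The normal form is a polynomial, and conjugacy can be read off from a jet of known order \cite[Chapter I]{IY}. In general, however, infinitely many terms can survive, and different normal forms can be conjugate. Much work has gone into removing this ambiguity (see, for example, \cite{Bai,KOW}), but the resulting unique normal forms are infinite series, built order by order. This leaves a basic question.

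\begin{quote}
\emph{Is there an algorithm that decides whether two polynomial vector fields with rational coefficients are conjugate at the origin?}
\end{quote}

Arnold \cite{Arn} asked the corresponding question for Lyapunov stability. Korda \cite{Korda} recently answered it in the negative, and Shevchenko, Liu, and Liu \cite{SLL} did the same for asymptotic stability of homogeneous fields. Those results concern degenerate singular points, since the stability of a hyperbolic one is determined by its eigenvalues. To our knowledge, the question for conjugacy has remained open in all three categories.

We answer it using an idea from algebraic dynamics. Extending an example of Lee and Nam \cite[Example 1.12]{YZ}, Bell \cite{Bell} considers a map that advances a counter $t$, freezes coordinates $x_1,\ldots,x_m$, and multiplies a coordinate $y_i$ by $x_i-t-1$. Iteration produces the falling factorials
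\[
H_n(T)=T(T-1)\cdots(T-n).
\]
One subvariety then meets another at time $n$ exactly when the equations
\begin{equation}\label{eq:LN}
H_n(x_1)=\cdots=H_n(x_m)=P(x_1,\ldots,x_m)=0
\end{equation}
have a complex solution, so Hilbert's tenth problem becomes a question about a single map. We let the order of a Taylor expansion play the role of time, so that a solution of \eqref{eq:LN} becomes an obstruction to a change of coordinates. Throughout, $\N$ contains $0$.

\begin{theorem}\label{thm:main}
Let $m\geq1$ and $P\in\Z[T_1,\ldots,T_m]$. There are polynomial vector fields $X_P$ and $X_P'$ on $\R^{7m+9}$, with integer coefficients and given explicitly in terms of $P$, such that the following hold at the origin.
\begin{enumerate}
\item If $P$ has no zero in $\N^m$, then $X_P$ and $X_P'$ are real-analytically conjugate.
\item If $P$ has a zero in $\N^m$, then $X_P$ and $X_P'$ are not formally orbitally equivalent, even over $\C$.
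\end{enumerate}
Both fields are Poincar\'e--Dulac normal forms, and they differ in a single monomial. Their common linear part is diagonal with nonzero integer eigenvalues.
\end{theorem}

Real-analytic conjugacy is the strongest of the relations defined above, and complex formal orbital equivalence is the weakest. One construction therefore handles all of them.

\begin{theorem}\label{thm:undec}
There are a hyperbolic diagonal linear vector field on $\R^{72}$ and an integer $\delta$ with the following property. No algorithm decides whether two polynomial vector fields with this linear part, integer coefficients, and degree at most $\delta$ are conjugate at the origin. This holds for formal, smooth, and analytic conjugacy over $\R$, for formal and analytic conjugacy over $\C$, and for the corresponding orbital equivalences.
\end{theorem}

The dynamics of our examples is very simple. They are triangular, so they can be integrated in closed form, and they are all topologically conjugate to the same linear saddle by the Hartman--Grobman theorem. Moreover, conjugacy of $k$-jets is decidable for each $k$ by quantifier elimination. Thus there is no computable bound on how far the normalization must be carried in order to tell two fields apart.

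The closest precedent we know is due to Denef and Lipshitz \cite{DL}. Using Euler operators in the manner of Adler \cite{Adler}, they observed that
\[
P(z_1\partial_{z_1},\ldots,z_m\partial_{z_m})\,G=\prod_i(1-z_i)^{-1}
\]
has a power series solution exactly when $P$ has no zero in $\N^m$. We also use Euler operators as counters. The frozen coordinates of Lee and Nam let us work with a first-order equation in which $P$ is merely a coefficient. That equation involves several derivations and several unknowns, whereas conjugacy concerns one vector field. We bridge this gap with a variant of the derivation behind Roberts's counterexample to Hilbert's fourteenth problem \cite{Rob}.

The same examples settle three neighbouring problems.

\begin{theorem}\label{thm:others}
In each of the formal, smooth, and analytic categories, the following problems, with polynomial data having rational coefficients, are undecidable.
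\begin{enumerate}
\item Are two automorphisms of $\R^{72}$ with a hyperbolic fixed point at the origin conjugate near that point?
\item Are two Hamiltonians on $\R^{144}$ with a nondegenerate critical point at the origin related by a local symplectic change of coordinates?
\item Does a vector field on $\R^{73}$ vanishing at the origin have a local first integral whose differential at the origin is nonzero?
\end{enumerate}
\end{theorem}

Section~\ref{sec:falling} rewrites the Lee--Nam construction as a differential equation. Section~\ref{sec:roberts} shows how to merge commuting vector fields into one. We prove Theorem~\ref{thm:main} in Section~\ref{sec:forms}, Theorem~\ref{thm:undec} in Section~\ref{sec:fixed}, and Theorem~\ref{thm:others} in Section~\ref{sec:others}.

\section{Falling factorials and a differential equation}\label{sec:falling}

A local problem cannot see a distant integer point, but it can see the line joining that point to the origin. We therefore homogenize. Fix $P\in\Z[T_1,\ldots,T_m]$ and an integer $d\geq\max(1,\deg P)$, and put
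\[
\widetilde P(h,x)=h^dP(x_1/h,\ldots,x_m/h),\qquad \mu_i=h^2z_i-x_i.
\]
On $S=\C[[h,x_1,\ldots,x_m,z_1,\ldots,z_m]]$, let $L_0$ be multiplication by $\widetilde P$, and let
\[
L_i=hz_i\partial_{z_i}+\mu_i\qquad(1\leq i\leq m).
\]
We study the equation
\begin{equation}\label{eq:pde}
L_0G_0+L_1G_1+\cdots+L_mG_m=h^d.
\end{equation}
To see the connection with \eqref{eq:LN}, set $h=1$ for a moment. Modulo the image of $L_i$ we have $z_i^{n+1}\equiv(x_i-n)z_i^n$. This is the Lee--Nam recursion, and it gives $z_i^{n+1}\equiv H_n(x_i)$.

For a vector or multi-index $z$, we write $|z|=\sum_i|z_i|$.

\begin{proposition}\label{prop:pde}
Equation \eqref{eq:pde} has a solution in $S$ modulo $(z_1^{n+1},\ldots,z_m^{n+1})$ if and only if \eqref{eq:LN} has no solution. In particular, it has no solution in $S$ if $P$ has a zero in $\N^m$. If $P$ has no such zero, then \eqref{eq:pde} has a solution in entire functions satisfying, for some constant $C$,
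\begin{equation}\label{eq:growth}
|G_i(h,x,z)|\leq Ce^{3|z|}\qquad\text{whenever }|h|,|x_1|,\ldots,|x_m|\leq1.
\end{equation}
\end{proposition}

\begin{proof}
A solution of \eqref{eq:LN} is a zero $a\in\{0,\ldots,n\}^m$ of $P$. Given one, set $H_{-1}=1$ and define $\Lambda:S\to\C((h))$ by
\[
\Lambda\Bigl(\sum_{b\in\N^m}g_b(h,x)z^b\Bigr)
=\sum_{b\in\N^m}g_b(h,ha)\prod_{i=1}^mh^{-b_i}H_{b_i-1}(a_i).
\]
A term on the right vanishes as soon as some $b_i>n$. Hence the sum is finite and $\Lambda$ kills $(z_1^{n+1},\ldots,z_m^{n+1})$. It kills $L_0S$ because $P(a)=0$. For $i\geq1$ it kills $L_iS$, because
\[
L_iz^b=(hb_i-x_i)z^b+h^2z_iz^b
\quad\text{and}\quad
(b_i-a_i)H_{b_i-1}(a_i)+H_{b_i}(a_i)=0.
\]
Since $\Lambda(h^d)=h^d\ne0$, the congruence has no solution.

For the converse, define
\[
\pi_a=e^{-h(z_1+\cdots+z_m)}\prod_{i=1}^m\frac{(hz_i)^{a_i}}{a_i!}\qquad(a\in\N^m).
\]
Then $\sum_a\pi_a=1$, and $L_i\pi_a=(ha_i-x_i)\pi_a$ for $i\geq1$. Choose integer polynomials $Q_i(a,h,x)$ with
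\[
\widetilde P(h,x)-h^dP(a)=\sum_{i=1}^m(x_i-ha_i)Q_i(a,h,x),
\]
and put $Q_0=1$. It follows that $\sum_{i=0}^mL_i(Q_i\pi_a)=h^dP(a)\pi_a$. If $P$ has no zero in $\{0,\ldots,n\}^m$, then
\begin{equation}\label{eq:G}
G_i=\sum_a\frac{Q_i(a,h,x)}{P(a)}\,\pi_a,
\end{equation}
summed over this box, solves the congruence.

If $P$ has no zero in $\N^m$, we sum \eqref{eq:G} over all of $\N^m$. We have $|P(a)|\geq1$, and $|Q_i(a,h,x)|\leq C2^{|a|}$ for $(h,x)$ in any given bounded set. The series therefore converge locally uniformly to entire functions, which satisfy \eqref{eq:pde} and \eqref{eq:growth}.
\end{proof}

\section{Come together}\label{sec:roberts}

Suppose that $W_1,\ldots,W_r$ are commuting vector fields. We shall build one vector field whose image detects membership in the \emph{sum} of their images. The price is six new coordinates, whatever the value of $r$.

Put $N=r+2$ and $A=\C[u_1,u_2,u_3,v_1,v_2,v_3]$, and define
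\begin{equation}\label{eq:data}
D=\sum_{l=1}^3u_l^N\partial_{v_l},\qquad
\sigma=(u_1u_2u_3)^{N-1},\qquad
\tau_j=u_1^{j-1}u_2^{r-j},\qquad
\kappa_j=\sigma/\tau_j
\end{equation}
for $1\leq j\leq r$. The $\tau_j$ are distinct monomials of degree $N-3$, and the $\kappa_j$ are monomials of degree $2N$. Our vector field is
\begin{equation}\label{eq:V}
V=D+\kappa_1W_1+\cdots+\kappa_rW_r.
\end{equation}
For $r=1$ and $W_1=\partial_w$, this is the derivation whose kernel is Roberts's non-finitely generated ring (see \cite{Rob,Fre}). Roberts obtains invariants by solving a sequence of equations $Db=f$. We do the same, but in degrees where $D$ just fails to be surjective.

Let $A(e,n)$ be the space of polynomials that are homogeneous of degree $n$ in $v$ and of degree $e+Nn$ in $u$. To control convergence we also need a norm. Put $U_l=u_l^N$. Every $f\in A$ is uniquely a sum $\sum_\rho u^\rho f_\rho(U,v)$ over $\rho\in\{0,\ldots,N-1\}^3$, and we set
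\[
\|f\|^2=\sum_\rho\int|f_\rho(U,v)|^2,
\]
integrating over the unit ball in the space $\C^6$ with coordinates $(U,v)$. Multiplication by a monomial does not increase this norm. By the mean value inequality, there is a constant $C_0$ such that
\begin{equation}\label{eq:mean}
|f(u,v)|\leq C_0\|f\|\qquad\text{whenever all }|u_l|,|v_l|\leq1/4.
\end{equation}

\begin{lemma}\label{lem:split}
Every $f\in A(3N-3,n)$ can be written as $f=Db+\sigma\gamma$, where
\[
b\in A(N-3,n+1),\qquad\gamma\in A(0,n),\qquad D\gamma=0,\qquad\|b\|,\|\gamma\|\leq\|f\|.
\]
\end{lemma}

\begin{proof}
The derivation $D$ acts on each $f_\rho$ as $\sum_lU_l\partial_{v_l}$. Put $D^*=\sum_lv_l\partial_{U_l}$. These two operators generate the action of $\mathfrak{sl}_2$ that comes from letting $SU(2)$ act on each pair $(U_l,v_l)$. That group preserves the ball and its measure, so $D^*$ is the adjoint of $D$. The operator $DD^*$ preserves bidegrees, and its eigenvalues are nonnegative integers by the representation theory of $\mathfrak{sl}_2$.

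A nonzero $f_\rho$ has degree $n$ in $v$ and degree $n+k$ in $U$, where
\[
k=(3N-3-|\rho|)/N\geq0,
\]
with equality only if $u^\rho=\sigma$. In this bidegree $DD^*=D^*D+k$. Let $\gamma_\rho$ be the orthogonal projection of $f_\rho$ to the kernel of $DD^*$. Then $\|D\gamma_\rho\|^2+k\|\gamma_\rho\|^2=0$. Hence $D\gamma_\rho=0$, and $\gamma_\rho=0$ unless $u^\rho=\sigma$.

On the orthogonal complement of its kernel, $DD^*$ has eigenvalues at least $1$. Thus
\[
b_\rho=D^*(DD^*)^{-1}(f_\rho-\gamma_\rho)
\]
satisfies $Db_\rho=f_\rho-\gamma_\rho$ and $\|b_\rho\|\leq\|f_\rho\|$. Take $b=\sum_\rho u^\rho b_\rho$ and $\gamma=\gamma_{(N-1,N-1,N-1)}$.
\end{proof}

Next we prove a universal identity, in which commuting indeterminates $\xi_1,\ldots,\xi_r$ stand in for the vector fields. Write $K=\sum_i\kappa_i\xi_i$.

\begin{lemma}\label{lem:series}
For each $j$ there is a series $B_j=\sum_{\alpha\in\N^r}b_{j,\alpha}\xi^\alpha$ such that
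\[
(D+K)B_j=\sigma\xi_j,
\]
where $b_{j,\alpha}\in A(N-3,|\alpha|)$ and $\|b_{j,\alpha}\|\leq C_1^{|\alpha|+1}$ for some constant $C_1$.
\end{lemma}

\begin{proof}
For a polynomial in $\xi$ over $A$, let $\|\cdot\|$ be the sum of the norms of its coefficients.

If $i\ne l$, then $\kappa_i\tau_l$ is a monomial in $u$ of degree $3N-3$ different from $\sigma$. It is therefore divisible by some $u_s^N$, and so it equals $D(v_s\kappa_i\tau_l/u_s^N)$. Consequently
\begin{equation}\label{eq:first}
K\tau_l=\sigma\xi_l+D\epsilon_l,
\end{equation}
where $\epsilon_l$ is a sum of $r-1$ monomials, linear in $\xi$ and with coefficients in $A(N-3,1)$.

Start with $\beta_1=-\epsilon_j$. Suppose that $\beta_n$ is a form of degree $n$ in $\xi$ with coefficients in $A(N-3,n)$. Apply Lemma~\ref{lem:split} to each coefficient of $K\beta_n$, and assign each monomial in $\xi$ to the first variable dividing it. This gives
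\[
K\beta_n=Db+\sigma\sum_l\xi_l\gamma_l,\qquad D\gamma_l=0,\qquad
\|b\|\leq r\|\beta_n\|,\qquad\sum_l\|\gamma_l\|\leq r\|\beta_n\|.
\]
Define
\[
\beta_n'=\beta_n-\sum_l\tau_l\gamma_l,\qquad
\beta_{n+1}=\sum_l\epsilon_l\gamma_l-b.
\]
These are forms of degrees $n$ and $n+1$, with coefficients in $A(N-3,n)$ and $A(N-3,n+1)$ respectively. We have $D\beta_n'=D\beta_n$, while \eqref{eq:first} gives $K\beta_n'=-D\beta_{n+1}$. Hence $B_j=\tau_j+\sum_{n\geq1}\beta_n'$ satisfies
\[
(D+K)B_j=(K\tau_j+D\beta_1)+\sum_{n\geq1}(K\beta_n'+D\beta_{n+1})=\sigma\xi_j.
\]
The bound follows from $\|\beta_n'\|\leq(r+1)\|\beta_n\|$ and $\|\beta_{n+1}\|\leq r^2\|\beta_n\|$.
\end{proof}

\begin{proposition}[Merging vector fields]\label{prop:merge}
Let $W_1,\ldots,W_r$ be commuting polynomial vector fields in variables $w$, let $V$ be as in \eqref{eq:V}, and let $g\in\C[[w]]$. Then $VF=\sigma g$ has a solution $F\in\C[[u,v,w]]$ if and only if
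\[
g=W_1F_1+\cdots+W_rF_r
\]
for some $F_j\in\C[[w]]$. If the $F_j$ are holomorphic on a neighbourhood $\Omega$ of $0$ and, for some $C_2$,
\begin{equation}\label{eq:type}
\sup_\Omega|W_1^{\alpha_1}\cdots W_r^{\alpha_r}F_j|\leq C_2^{|\alpha|+1}\qquad\text{for all }\alpha\text{ and }j,
\end{equation}
then $F$ can be chosen convergent.
\end{proposition}

\begin{proof}
Suppose that $VF=\sigma g$. View $F$ as a series in $u,v$, and let $F_j\in\C[[w]]$ be the coefficient of $\tau_j$. Every monomial of $DF$ is divisible by some $u_l^N$, and $\sigma$ is not. Comparing coefficients of $\sigma$ therefore gives $g=\sum_jW_jF_j$.

Conversely, given the $F_j$, put
\[
F=\sum_j\sum_\alpha b_{j,\alpha}\,W_1^{\alpha_1}\cdots W_r^{\alpha_r}F_j.
\]
This is a formal series because $b_{j,\alpha}$ is homogeneous of degree $|\alpha|$ in $v$. The $W_i$ commute with each other, with $D$, and with multiplication by elements of $A$. We may thus substitute $W_i$ for $\xi_i$ in Lemma~\ref{lem:series}, which gives $VF=\sigma\sum_jW_jF_j=\sigma g$.

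Now assume \eqref{eq:type}, and let $w\in\Omega$, $|u_l|\leq1/4$, and $|v_l|\leq\varepsilon/4$. By \eqref{eq:mean} and homogeneity in $v$, the term indexed by $(j,\alpha)$ has absolute value at most $C_0(C_1C_2)^{|\alpha|+1}\varepsilon^{|\alpha|}$. For small $\varepsilon$ the sum converges uniformly.
\end{proof}

\section{Two normal forms}\label{sec:forms}

We now express \eqref{eq:pde} through commuting vector fields. In order to obtain \eqref{eq:type}, we choose fields whose flows move $z$ by translations. Take the $7m+2$ coordinates
\[
w=\bigl(h,\ s_0,\ (x_i,z_i,c_i,p_i,q_i,s_i,t_i)_{1\leq i\leq m}\bigr),
\]
and consider the $r=2m+1$ vector fields
\begin{align*}
W_i&=c_i\partial_{z_i}+\mu_iq_i\partial_{p_i}+(\mu_i-h)t_i\partial_{s_i}&&(1\leq i\leq m),\\
W_{m+i}&=(c_ip_i-hz_iq_i)\partial_{s_i}+c_iq_i\partial_{t_i}&&(1\leq i\leq m),\\
W_r&=\widetilde P(h,x)\,\partial_{s_0}.
\end{align*}
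These fields commute. All of them kill $h$ and $x$, so only $[W_i,W_{m+i}]$ needs to be checked. This bracket visibly kills every coordinate other than $s_i$, and it kills $s_i$ because
\[
W_i(c_ip_i-hz_iq_i)=(\mu_i-h)c_iq_i=W_{m+i}\bigl((\mu_i-h)t_i\bigr).
\]

Form $V$ as in \eqref{eq:V}, so that $N=2m+3$, and put
\[
q=q_1\cdots q_m,\qquad g=h^dq.
\]
The fields $W_j$ and $V$ are triangular. Indeed, if we group the coordinates as
\[
(u_l,h,x_i,c_i,q_i),\qquad(v_l,z_i,t_i,s_0),\qquad(p_i),\qquad(s_1,\ldots,s_m),
\]
then each field sends a coordinate to a polynomial in the earlier groups. In particular, their flows are polynomial.

\begin{proposition}\label{prop:cohom}
If $P$ has a zero in $\N^m$, then $VF=\sigma g$ has no formal solution. Otherwise it has a convergent solution.
\end{proposition}

\begin{proof}
Suppose there is a formal solution. Then $g=\sum_jW_jF_j$ by Proposition~\ref{prop:merge}. For a series $f$ and a monomial $M$ in the five variables $c_i,p_i,q_i,s_i,t_i$, write $[M]f$ for the coefficient of $M$ when $f$ is expanded in those variables. Define
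\[
\ell_i(f)=[q_i]f+hz_i\,[c_ip_i]f.
\]
The formulas for the vector fields give
\[
\ell_i(W_if)=\mu_i[p_i]f+hz_i\partial_{z_i}[p_i]f=L_i([p_i]f),\qquad
\ell_i(W_{m+i}f)=-hz_i[s_i]f+hz_i[s_i]f=0.
\]
Let $\ell:\C[[w]]\to S$ be $\ell_1\cdots\ell_m$ followed by setting $s_0=0$. The $\ell_i$ commute with one another and with $L_j$ for $j\ne i$. Thus $\ell$ maps the image of $W_i$ into $L_iS$, the image of $W_{m+i}$ to zero, and the image of $W_r$ into $L_0S$. Since $\ell(g)=h^d$, equation \eqref{eq:pde} has a solution in $S$. By Proposition~\ref{prop:pde}, $P$ has no zero in $\N^m$.

Now suppose that $P$ has no such zero, and take entire functions $G_i$ as in Proposition~\ref{prop:pde}. Put
\[
F_i=\frac{q}{q_i}\,p_iG_i,\qquad F_{m+i}=-\frac{q}{q_i}\,s_i\,\partial_{z_i}G_i,\qquad F_r=s_0qG_0.
\]
Then $W_iF_i+W_{m+i}F_{m+i}=qL_iG_i$ and $W_rF_r=qL_0G_0$, so $\sum_jW_jF_j=g$.

It remains to verify \eqref{eq:type}. For $\zeta\in\C^r$, let $\phi_\zeta$ be the time-one map of $\sum_j\zeta_jW_j$. It is polynomial in $(\zeta,w)$, fixes $h$ and $x$, and sends $z_i$ to $z_i+\zeta_ic_i$. By Cauchy's estimate, $\partial_{z_i}G_i$ also obeys a bound of the form \eqref{eq:growth}. Hence there is a constant $C'$ with
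\[
|F_j(\phi_\zeta(w))|\leq C'e^{4|\zeta|}
\]
for all $\zeta\in\C^r$ and all $w$ in the unit polydisc. The derivative of order $\alpha$ of $F_j(\phi_\zeta(w))$ at $\zeta=0$ is $W_1^{\alpha_1}\cdots W_r^{\alpha_r}F_j(w)$. Cauchy's estimate with radii $\alpha_1,\ldots,\alpha_r$ bounds it by
\[
C'e^{4|\alpha|}\prod_i\frac{\alpha_i!}{\alpha_i^{\alpha_i}}\leq C'e^{4|\alpha|},
\]
where $0^0=1$. Proposition~\ref{prop:merge} now supplies a convergent solution.
\end{proof}

The coefficients of $V$ vanish to order at least two, so we still have to supply a linear part. Give the coordinates the following weights, where $1\leq i\leq m$.
\[
\begin{array}{c|cccccccc}
\text{coordinate}&u_l,h,x_i,t_i&z_i&q_i&v_l&c_i&p_i&s_i&s_0\\ \hline
\text{weight}&1&-1&2&N&-2N-1&2N+3&2N+2&2N+d
\end{array}
\]
Then $\mu_i$ has weight $1$, each $W_j$ lowers weights by $2N$, each $\kappa_j$ has weight $2N$, and $D$ preserves weights. Hence $V$ preserves weights. The monomial $\sigma g$ has weight
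\[
\lambda=3N-3+d+2m=4N-6+d.
\]
Since $N\geq5$, this exceeds the absolute value of every entry in the table.

Let $E$ be the diagonal linear field that multiplies each monomial in $u,v,w$ by its weight. Adjoin a last coordinate $y$, of weight $\lambda$, and define
\begin{equation}\label{eq:pair}
X_P=E+\lambda y\partial_y+V,\qquad X_P'=X_P+\sigma g\,\partial_y.
\end{equation}

\begin{lemma}\label{lem:dichotomy}
If $P$ has no zero in $\N^m$, there is a real convergent series $F(u,v,w)$ with
\begin{equation}\label{eq:F}
EF=\lambda F,\qquad VF=\sigma g.
\end{equation}
If $P$ has a zero in $\N^m$, then
\begin{equation}\label{eq:twisted}
(E+V-\lambda)F=\sigma g
\end{equation}
has no formal solution, and no series $Y\in\C[[u,v,w,y]]$ of the form $y+(\text{terms of order}\geq2)$ satisfies $X_P'Y\in(Y)$.
\end{lemma}

\begin{proof}
In the first case, take the convergent solution from Proposition~\ref{prop:cohom}. Keep only its terms of weight $\lambda$, and replace their coefficients by their real parts. The result still converges, and it satisfies \eqref{eq:F} because $V$ is real and preserves weights.

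In the second case, the part of weight $\lambda$ of a solution of \eqref{eq:twisted} would solve $VF=\sigma g$, contrary to Proposition~\ref{prop:cohom}. Suppose that $Y$ is as in the statement. By the implicit function theorem, $(Y)=(y-F)$ for some $F\in\C[[u,v,w]]$. This ideal is stable under $X_P'$, so it contains
\[
X_P'(y-F)=\lambda y+\sigma g-(E+V)F.
\]
Substituting $y=F$ gives \eqref{eq:twisted}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The fields \eqref{eq:pair} involve $6+(7m+2)+1=7m+9$ coordinates, have integer coefficients, and differ in one monomial. They preserve weights, so they commute with their common linear part $E+\lambda y\partial_y$.

Suppose that $P$ has no zero in $\N^m$, and let $F$ be as in \eqref{eq:F}. Since $\lambda\ne0$, we have $F(0)=0$. Moreover,
\[
X_P(y+F)=\lambda(y+F)+\sigma g.
\]
Thus the real-analytic change of coordinates
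\begin{equation}\label{eq:Psi}
\Psi(u,v,w,y)=(u,v,w,y+F(u,v,w))
\end{equation}
carries $X_P$ to $X_P'$.

Suppose instead that $P$ has a zero in $\N^m$ and that $\Phi_*X_P=\psi X_P'$ formally over $\C$. Comparing linear parts shows that multiplication by $\psi(0)$ permutes the eigenvalues. As $\lambda$ is the only eigenvalue of largest absolute value, $\psi(0)=1$. From $X_Py=\lambda y$ we see that $Y=y\circ\Phi^{-1}$ satisfies
\[
\psi X_P'Y=\lambda Y.
\]
The linear part of $Y$ is therefore a nonzero eigenvector for the simple eigenvalue $\lambda$, and after scaling $Y$ we may assume that it is $y$. This contradicts Lemma~\ref{lem:dichotomy}.
\end{proof}

\section{A fixed linear part}\label{sec:fixed}

The polynomial $P$ enters \eqref{eq:pair} only through the coefficient of $\partial_{s_0}$. Everything else depends on $m$ and $d$ alone. As in \cite{Bell}, we can fix both numbers by using a single Diophantine equation with a parameter.

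We use Matiyasevich's nine-unknowns theorem, proved in \cite{Jones}, which refines the negative solution of Hilbert's tenth problem \cite{Mat}. It states that for every computably enumerable set $\mathcal K\subseteq\N$ there is a polynomial $R\in\Z[T_0,T_1,\ldots,T_9]$ such that
\[
k\in\mathcal K\quad\Longleftrightarrow\quad R(k,T_1,\ldots,T_9)\text{ has a zero in }\N^9.
\]

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
Choose $\mathcal K$ to be noncomputable, and take $m=9$ and $d=\deg R$. For $k\in\N$, form the fields \eqref{eq:pair} with $P=R(k,T_1,\ldots,T_9)$. They live on $\R^{72}$, their linear part is independent of $k$, and their degrees are bounded independently of $k$. By Theorem~\ref{thm:main}, they are equivalent in all of the listed senses if $k\notin\mathcal K$, and in none of them if $k\in\mathcal K$. An algorithm for any one of these relations would therefore compute $\mathcal K$.
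\end{proof}

\begin{remark}
In the formal and smooth categories, dimension $27$ suffices. Take $d\geq2$ and $r=m+1$. Use only the coordinates $w=(h,x,z,q)$, where $q$ is now a single variable, with the commuting fields
\[
W_i=h^{d-1}(hz_i\partial_{z_i}+\mu_iq\partial_q)\quad(1\leq i\leq m),\qquad W_r=\widetilde Pq\partial_q,
\]
and with $g=h^{2d-1}q$. These fields preserve the degree in $q$, and they act on $qS$ as $h^{d-1}L_i$ and $L_0$. If $P$ has no zero in $\N^m$, then $g=\sum_iW_i(qG_i)+W_r(h^{d-1}qG_0)$. If it has one, the functional $\Lambda$ from Section~\ref{sec:falling} shows that $g$ is not in the sum of their images.

Give $u_l,v_l,h,x_i,z_i,q$ the weights $d,Nd,-2N,-2N,2N,-2Nd$. Then $V$ preserves weights, and the weight $\lambda$ of $\sigma g$ is less than $-2Nd$, so it again dominates the others in absolute value. The arguments above give Theorem~\ref{thm:main} in dimension $2m+9$, with real formal conjugacy in part (1). By Chen's theorem \cite{Chen}, smooth vector fields that are formally conjugate over $\R$ at a hyperbolic singular point are smoothly conjugate.
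\end{remark}

\section{The song remains the same}\label{sec:others}

The obstruction in Lemma~\ref{lem:dichotomy} is the absence of an invariant hypersurface tangent to $y=0$. It survives the passage to maps and to cotangent bundles, and a small change turns it into the absence of a first integral.

\begin{proof}[Proof of Theorem~\ref{thm:others}]
For each problem we construct an instance from $P$. Its answer is positive in the real-analytic category if $P$ has no zero in $\N^m$, and negative in the formal category otherwise. Taking $m=9$ and arguing as in Section~\ref{sec:fixed} then completes the proof.

(1) Put $V'=V+\sigma g\partial_y$. Both $V$ and $V'$ are triangular, so their time-one maps are polynomial automorphisms with rational coefficients. Let $\Theta$ and $\Theta'$ be these maps followed by the linear map $\Delta$ that multiplies each coordinate of weight $\nu$ by $2^\nu$. Their common linear part $\Delta$ is hyperbolic.

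If $P$ has no zero, the map $\Psi$ of \eqref{eq:Psi} commutes with $\Delta$ and carries $V$ to $V'$. It therefore conjugates $\Theta$ to $\Theta'$.

Conversely, since $y\circ\Theta=2^\lambda y$, a formal conjugacy gives a series $Y$ with nonzero linear part and $Y\circ\Theta'=2^\lambda Y$. After scaling, this linear part is $y$. Composition with $\Theta'$ preserves weights, so we may replace $Y$ by its part of weight $\lambda$. Then
\[
0=(e^{V'}-1)Y=\Bigl(1+\frac{V'}{2!}+\frac{(V')^2}{3!}+\cdots\Bigr)V'Y.
\]
The operator in parentheses is invertible because $V'$ raises the order of vanishing. Hence $V'Y=0$ and $X_P'Y=\lambda Y$. By Lemma~\ref{lem:dichotomy}, $P$ has no zero in $\N^m$.

(2) On the cotangent bundle, with momenta $\eta$, take
\[
\mathcal H=\langle\eta,X_P\rangle,\qquad\mathcal H'=\langle\eta,X_P'\rangle.
\]
The origin is a nondegenerate critical point because no weight is zero. If $P$ has no zero, the cotangent lift of $\Psi$ carries $\mathcal H$ to $\mathcal H'$.

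Conversely, a formal symplectic equivalence conjugates the two Hamiltonian vector fields. It therefore sends $y$ to an eigenfunction $Y$ of the second field, with eigenvalue $\lambda$ and nonzero linear part. The eigenvalues of the linearization are the weights and their negatives, so $\lambda$ is still simple, and we may assume that the linear part of $Y$ is $y$. The second field is tangent to $\eta=0$ and restricts there to $X_P'$. Applying Lemma~\ref{lem:dichotomy} to $Y|_{\eta=0}$ shows that $P$ has no zero in $\N^m$.

(3) Add a coordinate $\omega$ and take
\[
X''=E+V-\lambda\omega\partial_\omega+\omega\sigma g\,\partial_y.
\]
If $P$ has no zero and $F$ is as in \eqref{eq:F}, then $y-\omega F$ is an analytic first integral with differential $dy$ at the origin.

Conversely, let $Y$ be a formal first integral with $Y(0)=0$ and nonzero linear part. The only linear forms killed by the linear part of $X''$ are the multiples of $y$. Hence $(Y)=(y-G)$ for a series $G$ not involving $y$, and the invariance of this ideal gives
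\[
(E+V-\lambda\omega\partial_\omega)G=\omega\sigma g.
\]
The coefficient of $\omega$ in $G$ solves \eqref{eq:twisted}, so $P$ has no zero in $\N^m$.
\end{proof}

Both fields in Theorem~\ref{thm:main} vary with $P$, so our method does not decide whether there is an algorithm for linearizability. Nor does it reach low dimensions, and we do not know the least dimension in which conjugacy becomes undecidable.

\section*{AI declaration}

This paper, including its proofs, was written by an AI system.

\end{document}
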